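\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Non-Existence and Maximal Loss of BMO Regularity\\ for the 2d Incompressible Euler Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Vishik proved uniqueness for the two dimensional Euler equation among solutions whose vorticity stays in BMO, and Shikh Khalil recently obtained norm inflation in this space. We show that solutions in BMO need not exist. We construct a compactly supported vorticity in BMO whose unique weak solution has mean oscillation of order $\log(1/r)$ on balls of radius $r$, for all small $r$ and at every time in an interval $(0,T]$. This is the largest possible order. We also construct arbitrarily small data in VMO, smooth away from one point, whose solution is outside BMO at every $t\neq0$, and we find the optimal norm inflation for smooth data.
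\end{abstract}

\section{Introduction}

We study the incompressible Euler equation on $\R^2$, written for the vorticity $\omega$:
\begin{equation}\label{Euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{(-x_2,x_1)}{2\pi|x|^2}.
\end{equation}
Bounded integrable vorticity generates a unique global solution \cite{Y1}, and so does vorticity with a singularity as weak as $\log\log(1/|x|)$ \cite{Y2,Se}. Vishik \cite{V} showed that two solutions with the same data agree provided their vorticities remain in $BMO$, a space that contains $\log|x|$. His theorem does not say whether such a solution exists. In this paper we show that in general it does not, and we determine how much regularity can be lost.

\subsection{Overview of earlier work}

Several subspaces of $BMO$ that contain unbounded functions are propagated by \eqref{Euler}. Bernicot and Keraani \cite{BK1} proved this for the space $LBMO$, in which the means over nested balls obey an additional double logarithmic bound, and they raised the question for $BMO$ itself. Bernicot and Hmidi \cite{BH} considered the spaces $L^\alpha mo$, $0<\alpha<1$, where the mean oscillation at scale $r$ is $O(|\log r|^{-\alpha})$. They proved propagation under a similar additional bound, which is not needed for $\alpha>1$. For $\alpha=1$, Bernicot, Elgindi, and Keraani \cite{BEK} obtained propagation with an arbitrarily small loss in the exponent. See also Chen, Miao, and Zheng \cite{CMZ} for estimates with logarithmic loss, and In, Kim, Kim, and Lee \cite{IKKL} for uniqueness in larger mean oscillation spaces. For linear transport, $BMO$ is preserved by quasiconformal flows \cite{CJMO}, while an area preserving bi-Lipschitz map can increase the norm by at most the logarithm of its constant \cite{BK2}.

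On the side of ill-posedness, the critical Sobolev spaces and the spaces $C^k$ were treated by Bourgain and Li \cite{BL1,BL2}, Elgindi and Masmoudi \cite{EM}, and Elgindi and Jeong \cite{EJ1}; see \cite{SK2} for critical Besov spaces. Non-uniqueness with vorticity in every $L^q$, $q<\infty$, was recently obtained by Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song, and Zhang \cite{HQSZ}.

The closest work is that of Shikh Khalil \cite{SK1}. Its main theorem gives a family of H\"older continuous vorticities, small in $BMO$, whose $BMO$ norms become large in short time, at a triple logarithmic rate in the H\"older exponent. Each of these solutions is bounded and therefore stays in $BMO$, so the existence question remained open. Our proofs do not rely on \cite{SK1}.

\subsection{Main results}

We write $\lambda(x)=\log_+(1/|x|)$, for points as well as for numbers, and
$$
\osc(f,r)=\sup_{x\in\R^2}\fint_{B_r(x)}|f-f_{B_r(x)}|,\qquad |f|_{BMO}=\sup_{r>0}\osc(f,r),
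$$
where $f_B$ is the mean of $f$ over $B$. A \emph{weak solution} is a distributional solution of \eqref{Euler} that is weakly continuous and locally bounded in time with values in $L^{p_0}\cap L^{p_1}$, for some $1\le p_0<2<p_1$. This class includes the $BMO$ solutions in Vishik's theorem. For data in $L^1\cap L^4$, global weak solutions exist \cite{DM}, and every weak solution conserves all $L^q$ norms \cite{DL}.

If $\omega_0\in BMO$ has compact support, then $|\omega_0|_{L^q}\le C_0q$ by the John--Nirenberg inequality. H\"older's inequality with $q=2+\lambda(r)$ then gives, for every weak solution,
\begin{equation}\label{Upper}
\osc(\omega(t),r)\le 2|B_r|^{-1/q}|\omega_0|_{L^q}\le CC_0(1+\lambda(r)).
\end{equation}
This bound uses only the distribution function of the data. Our first theorem says that its order is attained immediately and at all small scales.

\begin{theorem}[Non-existence in $BMO$, with maximal loss]\label{T1}
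There are constants $T,c,C>0$ and a compactly supported $\omega_0$, locally Lipschitz away from the origin and with $|\omega_0|_{BMO}\le C$, such that \eqref{Euler} has exactly one weak solution on each interval $[0,T']\subset[0,T]$, and
\begin{equation}\label{Main}
c\,t\log\frac1r-C\ \le\ \osc(\omega(t),r)\ \le\ C\Big(1+\log\frac1r\Big)\qquad\text{for all } 0\le t\le T,\ 0<r<1.
\end{equation}
In particular, $\omega(t)\notin BMO$ for every $0<t\le T$.

More generally, let $\Theta:[0,\infty)\to[0,\infty)$ be nondecreasing and $c$-Lipschitz, with $\Theta(0)=0$. Then $\omega_0$ can be chosen so that $|\omega_0(x)|\le C+\Theta(\lambda(x))$ and the same conclusions hold with $c\,t\log(1/r)$ replaced by
\begin{equation}\label{mDef}
m(t,r)=\min\big\{c\,t\lambda(r),\ \Theta(\lambda(r)/2)\big\}.
\end{equation}
\end{theorem}

\begin{remark}
The scaling $a\omega(at,x)$ makes the data as small, and the time interval as long, as we like. Every unbounded $\Theta$ gives non-existence. Thus bounded data always stay in $BMO$, while an arbitrarily weak singularity can produce an instantaneous exit.
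\end{remark}

The second theorem covers all times with a single solution, and it allows more regular data.

\begin{theorem}[Loss at every nonzero time]\label{T2}
Let $0\le\alpha<1$ and $\epsilon>0$. There is a compactly supported $\omega_0$, smooth away from the origin, with
$$
\osc(\omega_0,r)\le\epsilon\,(1+\lambda(r))^{-\alpha}\qquad\text{for all } r>0,
$$
that has a unique global weak solution, and this solution satisfies
$$
\limsup_{r\to0}\ \Big(\log\frac1r\Big)^{2\alpha-1}\osc(\omega(t),r)>0\qquad\text{for every } t\neq0.
$$
\end{theorem}

\begin{remark}
For $\alpha=0$ the order is again maximal. For $0<\alpha<\frac12$ the data belong to $VMO$, and $\omega(t)\notin BMO$ for all $t\ne0$. Since $1-2\alpha>-\alpha$, the space $L^\alpha mo$ is not propagated for any $\alpha<1$. Hence the additional hypothesis in \cite{BH} cannot be dropped.
\end{remark}

For smooth data, $|\omega(t)|_{BMO}\le|\omega(t)|_{L^\infty}=|\omega_0|_{L^\infty}$. This bound is sharp, including the constant.

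\begin{theorem}[Optimal norm inflation]\label{T3}
For all $0<\epsilon<1$ and $M>\epsilon$ there is $\omega_0\in C_c^\infty(\R^2)$ such that
$$
|\omega_0|_{BMO}\le\epsilon,\qquad |\omega_0|_{L^\infty}\le M,\qquad\text{and}\qquad |\omega(t)|_{BMO}\ge M-\epsilon\quad\text{for all } \epsilon\le t\le 1/\epsilon.
$$
\end{theorem}

\begin{corollary}[Generic non-existence]\label{C4}
Let $\mathcal X$ be the completion of the mean zero functions in $C_c^\infty(\R^2)$ in the norm $|\omega|_{L^1}+|\omega|_{BMO}+|K*\omega|_{L^2}$. For all data in a dense $G_\delta$ subset of $\mathcal X$, the global weak solution is unique and $\omega(t)\notin BMO$ for every $t\ne0$.
\end{corollary}

\begin{remark}
We do not know whether the factor $t$ in \eqref{Main} can be removed, whether data in $L^\alpha mo$ with $\frac12\le\alpha<1$ can leave $BMO$, or whether weak solutions are unique for all $BMO$ data.
\end{remark}

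\subsection{Sketch of the proof}

The construction has three ingredients.

\textbullet\ \textit{A logarithmic wedge next to a line of symmetry.} As in \cite{SK1}, we let a hyperbolic flow deform a logarithmic profile. We do not use a radial profile, since $\log|Mx|$ is bounded in $BMO$ uniformly over invertible matrices $M$. Consider instead $\sgn(x_2)\log_+|x_2/x_1|$, which is in $BMO$. The linear flow $(Sx_1,-Sx_2)$ turns it into
$$
\sgn(x_2)\big(\log|x_2/x_1|+2St\big)_+,
$$
whose mean oscillation on balls centered at the origin is of order $St$. The cross $\frac\pi2\sgn(x_1x_2)$ of Bahouri and Chemin \cite{BC} supplies $S\approx\log(1/r)$ at scale $r$.

\textbullet\ \textit{Regularity in the half-plane.} The deformed wedge is large, so we cannot treat it as a small bounded perturbation. However, its restriction to the upper half-plane stays bounded in $BMO$, and this is enough to control the velocity gradient. To keep this property under the nonlinear flow, we use two transported coordinates: the \emph{final} horizontal position $\phi$ and the \emph{initial} height $\psi$ of a particle. We show that $\log|\phi|$ and $\log\psi$ are bounded in $BMO$ of the half-plane. The argument combines the cone and bounded distortion estimates of hyperbolic dynamics with Reimann's observation \cite{R} that Zygmund vector fields on the line have quasisymmetric flows.

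\textbullet\ \textit{A fixed point with conditions at two times.} The wedge must be centered on the stable curve $\{\phi=0\}$ of the flow that it helps to create. We therefore prescribe the vorticity as a function of $(\phi,\psi)$ and apply the Schauder--Tychonoff theorem. The initial vorticity is an output of this argument.

The other results follow from the solution in Theorem \ref{T1} by mollification and by gluing widely separated scales, in the spirit of \cite{BL1}.

\subsection{Notation}

We set $\Lambda=1+\lambda$, $J=\operatorname{diag}(1,-1)$, $B_r=B_r(0)$, and $H=\{x_2>0\}$. Matrices carry the operator norm. The $BMO$ norm of the half-plane is
$$
[g]_H=\sup_B\fint_{B\cap H}|g-g_{B\cap H}|,
$$
where $B$ runs over balls centered in $\overline H$. It is comparable to the $BMO$ norm of the even extension of $g|_H$. Hence the John--Nirenberg inequality holds on the sets $B\cap H$, and for two such balls $B'\subset B$ of radii $r'\le r$ the means differ by at most $C[g]_H(1+\log(r/r'))$.

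\subsection{Organization}

Section \ref{S2} contains Biot--Savart and stability estimates. In Section \ref{S3} we study the flows of a class of hyperbolic velocity fields. The solution is constructed in Section \ref{S4}, and its mean oscillation is estimated in Section \ref{S5}. The main results are proved in Section \ref{S6}.

\section{Preliminary Results}\label{S2}

We begin with the Biot--Savart law for vorticity that is odd in $x_2$. Part (a) below is a half-plane case of the regularity theory in \cite{CDS}. Part (b) is a variant of the Key Lemma of Kiselev and \v Sver\'ak \cite{KS} and of Elgindi's decomposition \cite{E}. Put
$$
k_1(y)=\frac{y_1y_2}{\pi|y|^4},\qquad k_2(y)=\frac{y_2^2-y_1^2}{2\pi|y|^4}.
$$
Both kernels are even and have mean zero on every half-circle centered at the origin.

\begin{lemma}\label{BS}
Let $g$ be odd in $x_2$ and supported in $B_{10}$, with $[g]_H\le N$, and let $u=K*g$.

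\emph{(a)} We have $[\nabla u]_H\le CN$.

\emph{(b)} Suppose also that $g$ is locally Lipschitz away from the origin, and that $|g|\le N(1+\kappa\lambda)$ and $|\nabla g(y)|\le N|y|^{-1-2\kappa}$ for some $0<\kappa<1$. Then
$$
|\nabla u(x)-S(|x|)J|\le CN(1+\kappa\lambda(x)),\qquad\text{where}\quad S(r)=\int_{|y|>r}k_1g\,dy.
$$
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
We have $\partial_1u_1=\mathrm{p.v.}\,k_1*g$ and $\partial_1u_2=\mathrm{p.v.}\,k_2*g+g/2$. Since $\partial_2u_2=-\partial_1u_1$ and $\partial_2u_1=\partial_1u_2-g$, it is enough to study $\partial_1u$. For a ball $B$ centered in $\overline H$, write
\begin{equation}\label{Split}
g=G_B+g_{B\cap H}\sgn x_2,\qquad\text{so that}\qquad\Big(\fint_{2^iB}|G_B|^2\Big)^{1/2}\le C(1+i)N\quad(i\ge0).
\end{equation}
The bound holds because $|G_B|$ is the distance from the even extension of $g|_H$ to $g_{B\cap H}$.

(a) The operator $\mathcal R=\partial_1\nabla^\perp\Delta^{-1}$ maps $\sgn x_2$ to zero modulo constants. Indeed, if $\varphi\in C_c^\infty$ has mean zero, then $\mathcal R\varphi$ is integrable and has integral zero on every horizontal line. So only $G_B$ contributes to the oscillation of $\partial_1u$ on $B$. For the part of $G_B$ in $2B$ we use the $L^2$ bound for $\mathcal R$, and for the rest we use $|\nabla k_j(y)|\le C|y|^{-3}$. By \eqref{Split}, the mean oscillation on $B$ is at most $CN\sum_i2^{-i}(1+i)$.

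(b) By symmetry let $x\in\overline H$, and put $r=|x|$ and $N_x=N(1+\kappa\lambda(x))$. If $r\ge1$, the claim follows from the Lipschitz bound in $B_{1/2}(x)$ and from $|g|_{L^1}\le CN$. Let $r<1$. We split $\mathrm{p.v.}\int k_j(x-y)g(y)\,dy$ into three regions.

The ball $|x-y|<\frac12r^{1+2\kappa}$ contributes at most $CN$, by the Lipschitz bound.

Next come $C(1+\kappa\lambda(x))$ dyadic annuli $\rho<|x-y|<2\rho$, the last of which has outer radius $\rho_1\in[2r,4r)$. On each we use \eqref{Split} with $B=B_{2\rho}(x)$. The term $G_B$ contributes at most $CN$. The integral of $k_j(x-y)\sgn y_2$ over the annulus is zero if $2\rho\le x_2$. Otherwise it is $O(x_2/\rho)$, because it would be zero with $\sgn(y_2-x_2)$ in place of $\sgn y_2$. Since $|g_{B\cap H}|\le CN_x$, the annuli contribute at most $CN_x$ in total.

Finally, $|g(y)|\le N_x$ for $|y|\ge r$, and $|k_j(x-y)-k_j(y)|\le Cr|y|^{-3}$ for $|y|\ge8r$. So the integral over $|x-y|>\rho_1$ differs from $\int_{|y|>r}k_jg$ by at most $CN_x$. The latter integral is $S(r)$ for $j=1$, and it is zero for $j=2$ because $g$ is odd in $y_2$.
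\end{proof}

The next lemma is a form of Yudovich's energy estimate \cite{Y1}. It also holds backward in time.

\begin{lemma}\label{Stab}
Let $\omega$ be a weak solution on $[0,\tau]$. Let $\bar\omega$ belong to the same class and solve $\partial_t\bar\omega+\dv(\bar u\bar\omega)=\dv F$, with $\bar u=K*\bar\omega$. Suppose that $|u-\bar u|\le W$, where $W\ge1$, and that $|\nabla\bar u|\le L_1+G$, where $|G(t)|_{L^q}\le L_2q$ for all $q\ge2$. If $0<\varepsilon\le e^{-2}$ and
$$
|u(0)-\bar u(0)|_{L^2}+\int_0^\tau|F|_{L^2}\,dt\le\varepsilon,
$$
then $|u(t)-\bar u(t)|_{L^2}\le2We^{L_1t}\varepsilon^{1-8L_2t}$ for $0\le t\le\tau$.
\end{lemma}

\begin{proof}
The velocities are bounded, with gradients in $L^2$, and their time derivatives are in $L^1_tL^2_x$. So $w=u-\bar u$ lies in $L^2$ and the energy estimate is justified:
$$
\frac12\frac{d}{dt}|w|_{L^2}^2\le L_1|w|_{L^2}^2+L_2q\,W^{2/q}|w|_{L^2}^{2-2/q}+|F|_{L^2}|w|_{L^2}.
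$$
Take $q=\log(1/\varepsilon)$ and $Y=\varepsilon+|w|_{L^2}/W$. Then $Y^{-2/q}\le e^2<8$, so $\dot Y\le(L_1+8L_2q)Y+|F|_{L^2}$. Gronwall's inequality gives the result.
\end{proof}

\section{Hyperbolic Velocity Fields}\label{S3}

In this section we introduce the class of velocity fields for the fixed point argument. Lemma \ref{Cone} describes the geometry of their flows, and Lemma \ref{Dist} is the main estimate of the paper.

We will fix $0<\eta\le1/100$ first, and set $\kappa=\eta^2$. Then we fix $A,Z\ge1$, and finally $T$. In Sections \ref{S3}--\ref{S5}, the constants $C$ are absolute, $C_\eta$ depends only on $\eta$, and $C_*\ge1$ depends only on $\eta,A,Z$. We take $T$ so small that each of the finitely many products $C_*T$ below is at most $\kappa/100$. In particular $T\le10^{-6}$.

Let $\V$ be the set of continuous divergence free fields $v:[0,T]\times\R^2\to\R^2$ such that $v(t,0)=0$, $v_1$ is even and $v_2$ is odd in $x_2$, and for every $t$,
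\begin{equation}\label{Class}
|\nabla v(t,x)-\lambda(x)J|\le\eta\lambda(x)+A\quad\text{for a.e. }x,\qquad\quad[\nabla v(t)]_H\le Z.
\end{equation}
Call a matrix $M$ \emph{admissible with rate} $a\ge0$ if $|M-aJ|\le\eta a+A$. Averages of admissible matrices are admissible. Integrating along segments gives
\begin{equation}\label{Chord}
v(t,x)-v(t,y)=M(x-y),\quad M\text{ admissible with rate } a=\fint_{[x,y]}\lambda\le C+\min\{\lambda(x),\lambda(x-y)\},
\end{equation}
first for almost all pairs $x\neq y$ and then, by continuity, for all. Thus $v$ is log-Lipschitz and has a unique area preserving flow, which fixes the origin and preserves $H$. Let $X(s;t,x)$ be the position at time $s$ of the particle that is at $x$ at time $t$, and define
$$
\phi(t,x)=X_1(T;t,x),\qquad\psi(t,x)=X_2(0;t,x).
$$
Both functions are constant along trajectories. A \emph{chord} is the difference $\xi(s)$ of two distinct trajectories.

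\begin{lemma}\label{Cone}
Let $v\in\V$ and $t\in[0,T]$.

\emph{(a)} If a chord is horizontal at time $t$, then $|\xi_2(s)|\le2\eta|\xi_1(s)|$ for $s\ge t$, and $|\xi(s)|\le2|\xi(s')|$ for $t\le s\le s'$. The same holds for vertical chords, with time reversed and the coordinates exchanged.

\emph{(b)} The set $\Gamma_t=\{\phi(t,\cdot)=0\}$ is the graph $x_1=\gamma_t(x_2)$ of a $2\eta$-Lipschitz function with $\gamma_t(0)=0$, and $\phi$ has the sign of $x_1-\gamma_t(x_2)$.

\emph{(c)} Put $\delta_t(x)=|x_1-\gamma_t(x_2)|$. Whenever the ratios are defined,
$$
\Big|\log\frac{|\phi|}{\delta_t}\Big|+\Big|\log\frac{\psi}{x_2}\Big|\le C_*T\Lambda(x),\qquad\log\frac{\psi}{x_2}\ge\frac12t\lambda(x)-1.
$$
The local Lipschitz constants of $\phi$ and $\psi$ at $x\neq0$ are at most $e^{C_*T\Lambda(x)}$.
\end{lemma}

\begin{proof}
If $\dot\xi=M\xi$ and $\theta=\xi_2/\xi_1$, then
\begin{equation}\label{Slope}
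\dot\theta=M_{21}+(M_{22}-M_{11})\theta-M_{12}\theta^2,\qquad\frac{d}{ds}\log|\xi_1|=M_{11}+M_{12}\theta.
\end{equation}
For admissible $M$ and $|\theta|\le1$, this gives $|\dot\theta+2a\theta|\le2\eta a+2A$ and $\frac{d}{ds}\log|\xi_1|\ge-2A$. Hence $\frac{d}{ds}|\theta|\le2A$ when $\eta\le|\theta|\le1$, and so $|\theta|\le\eta+2AT\le2\eta$. This proves (a) for horizontal chords. Reversing time and exchanging the coordinates preserves admissibility, which gives the vertical case.

The curve $\Gamma_t$ is the preimage of the vertical axis, so its chords are vertical at time $T$. By (a) it is a Lipschitz graph. The horizontal chord from $(\gamma_t(x_2),x_2)$ to $x$ has first component $\phi(t,x)$ at time $T$, and by (a) this component does not change sign. This proves (b).

By \eqref{Chord} with $y=0$, we have $|\frac{d}{ds}\Lambda(X)|\le C_*\Lambda(X)$. So $\Lambda(X)/\Lambda(x)$ stays between $e^{-C_*T}$ and $e^{C_*T}$. Every chord with an endpoint on the trajectory of $x$ therefore has $|M|\le C_*\Lambda(x)$. This gives the Lipschitz bounds and, by \eqref{Slope}, the bound on $|\phi|/\delta_t$. Since $v_2=0$ on $\partial H$, we also have $\dot X_2/X_2=M_{22}$, where $M$ is the matrix in \eqref{Chord} for the segment from $(X_1,0)$ to $X$. Its rate lies between $\lambda(X)$ and $\lambda(X)+C$. Thus
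$$
-C_*\Lambda(x)\le\dot X_2/X_2\le-(1-\eta)\lambda(X)+A\le-\tfrac12\lambda(x)+C_*,
$$
and integration over $[0,t]$ completes (c).
\end{proof}

For a positive function $\rho$, set
$$
D_\rho(x,y)=1+\log\frac{(\rho(x)+\rho(y)+|x-y|)^2}{\rho(x)\rho(y)}\ \ge\ 1+\Big|\log\frac{\rho(x)}{\rho(y)}\Big|.
$$

\begin{lemma}[Bounded distortion]\label{Dist}
Let $v\in\V$ and $t\in[0,T]$. Then
\begin{align}
\Big|\log\frac{|\phi(t,x)|}{|\phi(t,y)|}-\log\frac{\delta_t(x)}{\delta_t(y)}\Big|&\le\frac12D_{\delta_t}(x,y)&&\text{for }x,y\in\overline H\setminus\Gamma_t,\label{DistPhi}\\
\Big|\log\frac{\psi(t,x)}{\psi(t,y)}-\log\frac{x_2}{y_2}\Big|&\le\frac12D_{x_2}(x,y)&&\text{for }x,y\in H.\label{DistPsi}
\end{align}
\end{lemma}

\begin{proof}
Let $\bar x=(\gamma_t(x_2),x_2)$ and $\bar y=(\gamma_t(y_2),y_2)$. Let $X,Y,\bar X,\bar Y$ be the trajectories through $x,y,\bar x,\bar y$ at time $t$. The chords $\xi=X-\bar X$ and $\zeta=Y-\bar Y$ are horizontal at time $t$, so their slopes $\theta$ and $\theta'$ are bounded by $2\eta$ for $s\ge t$. Put
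$$
w=|\theta-\theta'|,\qquad z=\log\frac{|\xi_1|}{|\zeta_1|},\qquad R=|\xi|+|\zeta|+|\bar X-\bar Y|,\qquad d=1+\log\frac{R^2}{|\xi||\zeta|}.
$$
With $D=D_{\delta_t}(x,y)$, the claim \eqref{DistPhi} is that $|z(T)-z(t)|\le D/2$.

\textbf{A common matrix for both chords.} Let $M$ be the mean of $\nabla v(s)$ over $B_{2R}(\bar X)\cap H$. It is admissible with some rate $a\geq0$. Let $M'$ be the mean over $B_{2|\xi|}(\bar X)\cap H$. Morrey's inequality in $W^{1,4}$ and the John--Nirenberg inequality give $|\dot\xi-M'\xi|\le CZ|\xi|$, and we also have $|M-M'|\le CZd$. The same argument applies to $\zeta$, so
$$
|\dot\xi-M\xi|\le CZd\,|\xi|,\qquad|\dot\zeta-M\zeta|\le CZd\,|\zeta|.
$$
Thus \eqref{Slope} holds for both chords with this $M$, up to errors $O(Zd)$. Subtracting, and using $w\le1\le d$, we obtain
\begin{align*}
\dot w&\le\big(M_{22}-M_{11}-M_{12}(\theta+\theta')\big)w+CZd\le-aw+C_*d,\\
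|\dot z|&\le|M_{12}|w+CZd\le aw+C_*d.
\end{align*}
The rate $a$ may be very large, but it cancels in the sum: $\dot w+|\dot z|\le C_*d$. Since $w(t)=0$ and $w\ge0$,
\begin{equation}\label{zBound}
|z(s)-z(t)|\le C_*\int_t^sd(s')\,ds'.
\end{equation}

\textbf{Control of $d$.} By Lemma \ref{Cone}(a), the lengths $|\xi|$ and $|\zeta|$ do not drop below half of their values at time $t$. The chord $\bar X-\bar Y$ is vertical at time $T$, so its length is at most $2|\bar x-\bar y|\le4|x-y|$. Therefore
$$
d(s)=1+\log\frac{(|\xi|+|\zeta|)^2}{|\xi||\zeta|}+2\log\Big(1+\frac{|\bar X-\bar Y|}{|\xi|+|\zeta|}\Big)\le C+|z(s)|+D\le CD+|z(s)-z(t)|,
$$
where we used $1+|z(t)|\le D$. Now \eqref{zBound} and Gronwall's inequality give $|z(T)-z(t)|\le C_*TD\le D/2$.

For \eqref{DistPsi}, take $\bar x=(x_1,0)$ and $\bar y=(y_1,0)$, and repeat the argument backward in time with the coordinates exchanged. The base points stay on $\partial H$, so $\xi_2(0)=\psi(t,x)$ and $\zeta_2(0)=\psi(t,y)$. The chord $\bar X-\bar Y$ is always horizontal, so its length at earlier times is at most $2|x-y|$.
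\end{proof}

We will also use the increasing function $h(s)=\phi(0,(s,0))$, $s>0$, which describes the flow along $\partial H$.

\begin{proposition}\label{LogBMO}
For $v\in\V$ and $t\in[0,T]$, we have $[\log|\phi|]_H+[\log\psi]_H+[\log h(\psi)]_H\le C$.
\end{proposition}

\begin{proof}
Let $\rho$ be $\delta_t$ or $x_2$, and let $B$ be a ball of radius $r$ centered in $\overline H$. Integration along horizontal or vertical lines, respectively, gives
\begin{equation}\label{LogInt}
\fint_{B\cap H}\log(2+6r/\rho)\le C.
\end{equation}
Since $\rho$ is $2$-Lipschitz, $D_\rho(x,y)\le1+\log(2+6r/\rho(x))+\log(2+6r/\rho(y))$ for $x,y\in B\cap H$. So the mean of $D_\rho$ over $(B\cap H)^2$ is bounded. By Lemma \ref{Dist}, the increments of $\log|\phi|$ and $\log\psi$ are at most $2D_{\delta_t}$ and $2D_{x_2}$. This proves the first two bounds. The third follows from the second, because \eqref{DistPhi} at $t=0$ for the points $(s,0)$ and $(s',0)$ gives $|\log h(s)-\log h(s')|\le C+\frac32|\log s-\log s'|$.
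\end{proof}

\section{Construction of the Solution}\label{S4}

In this section we attach a vorticity to each $v\in\V$ and find a fixed point. Set $c=\kappa^2$, and let $\Theta$ be as in Theorem \ref{T1}. No constant will depend on $\Theta$. On $H$ define the cross
$$
b=\frac\pi2\sgn(\phi)\,\min\Big\{1,\ \frac{|\phi|}{\psi^{1+\kappa}},\ \frac{\psi}{|\phi|^{1+\kappa}},\ (2-|\phi|-\psi)_+\Big\}
$$
and the wedge
$$
f=\min\big\{\kappa\sigma_+,\ \Theta(\lambda(\psi))\big\},\qquad\sigma=\log\frac{h(\psi)}{|\phi|},
$$
with $\sigma=+\infty$ on $\Gamma_t$. Extend $b$ and $f$ to be odd in $x_2$, and put $\Omega[v]=b+f$. This function is constant along the trajectories of $v$.

\begin{proposition}\label{Profile}
For $v\in\V$ and $t\in[0,T]$, the function $\Omega=\Omega[v](t)$ is supported in $B_{10}$ and locally Lipschitz away from the origin. It satisfies
\begin{gather}
|\Omega|\le C(1+\kappa\lambda),\qquad|\nabla\Omega|\le C|x|^{-1-2\kappa},\qquad[\Omega]_H\le C,\label{ProfileBounds}\\
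\Big|\int_{|y|>r}k_1\Omega\,dy-\lambda(r)\Big|\le C\kappa\lambda(r)+C_\eta\qquad(r>0).\label{Strain}
\end{gather}
\end{proposition}

\begin{proof}
We work in $H$, and write $U\simeq V$ if $|\log(U/V)|\le C+C_*T\lambda(x)$. We have $|x|/3\le\max\{\delta_t,x_2\}\le2|x|$, so Lemma \ref{Cone}(c) gives $\nu:=\max\{|\phi|,\psi\}\simeq|x|$. The same lemma shows that $h(s)/s$, its reciprocal, and the local Lipschitz constant of $h$ at $s$ are at most $e^{C_*T\Lambda(s)}$.

\textbf{Support and size.} Where $f>0$, we have $\psi<1$ and $|\phi|<h(\psi)\le2$. So $\nu\le2$ wherever $\Omega\ne0$, and Lemma \ref{Cone}(c) places the support in $B_{10}$. Where $f>0$, we also have $\psi\le\nu\le\psi e^{C_*T\Lambda(\psi)}$. It follows that
\begin{equation}\label{OnWedge}
\Lambda(\psi)\le C\Lambda(x)\quad\text{and}\quad\psi\simeq h(\psi)\simeq|x|\qquad\text{on }\{f>0\}.
\end{equation}
Since $|b|\le\pi/2$ and $f\le\kappa^2\lambda(\psi)$, the first bound in \eqref{ProfileBounds} follows.

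\textbf{Gradient.} Away from the origin, $b$ and $f$ are continuous across $\Gamma_t$ and vanish on $\partial H$. In the definition of $b$, the second entry can be the minimum only if $\psi=\nu$, and the third only if $|\phi|=\nu$. So the gradient of $b$ in the variables $(\phi,\psi)$ is at most $C\nu^{-1-\kappa}$, and $|\nabla b|\le C|x|^{-1-\kappa-C_*T}$.

Where $f=\Theta(\lambda(\psi))>0$, we have $|\nabla f|\le|\nabla\psi|/\psi$. Where $0<f=\kappa\sigma<\Theta(\lambda(\psi))$, we have $\sigma\le\kappa\lambda(\psi)$, that is, $|\phi|\ge h(\psi)\psi^\kappa$, and
$$
|\nabla f|\le\frac{|\nabla(h(\psi))|}{h(\psi)}+\frac{|\nabla\phi|}{|\phi|}.
$$
By \eqref{OnWedge}, $|\nabla f|\le C|x|^{-1-\kappa-C_*T}$ in both cases. This gives the second bound.

\textbf{Oscillation.} The wedge is a function of $\log|\phi|$, $\log\psi$, and $\log h(\psi)$ that is $\kappa$-Lipschitz in each variable. By Proposition \ref{LogBMO}, $[f]_H\le C\kappa$. This gives the third bound.

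\textbf{Strain.} Since $k_1$ has mean zero on half-circles, each dyadic annulus contributes at most $C[f]_H$ to $\int_{|y|>r}k_1f$. The total is at most $C\kappa\Lambda(r)$.

For the cross, consider $y\in H\cap B_1$ with $|y_1|\ge3\eta|y|$ and $y_2\ge\eta|y|$. By Lemma \ref{Cone}, $\phi$ has the sign of $y_1$ there, and
$$
C^{-1}\eta|y|^{1+\kappa/4}\le|\phi|,\ \psi\le C|y|^{1-\kappa/4}.
$$
Hence $b=\frac\pi2\sgn y_1$ at these points when $|y|$ is below a radius depending only on $\eta$. The remaining sectors have total angle $O(\eta)$, and $|k_1|\le C\eta|y|^{-2}$ on them. Finally,
$$
\int_{r<|y|<1}k_1(y)\,\frac\pi2\sgn(y_1y_2)\,dy=\lambda(r).
$$
Thus $\int_{|y|>r}k_1b$ differs from $\lambda(r)$ by at most $C\eta^2\lambda(r)+C_\eta$, which proves \eqref{Strain}.
\end{proof}

\begin{proposition}\label{Fixed}
The constants $\eta,A,Z,T$ can be chosen so that the map
$$
(\mathcal Tv)(t,x)=(K*\Omega[v])(t,x)-(K*\Omega[v])(t,0)
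$$
has a fixed point in $\V$.
\end{proposition}

\begin{proof}
Lemma \ref{BS} and Proposition \ref{Profile} give
$$
|\nabla\mathcal Tv-\lambda J|\le C\eta^2\lambda+C_\eta,\qquad[\nabla\mathcal Tv]_H\le C.
$$
These constants do not depend on $A$ or $Z$. Fix $\eta$ with $C\eta\le1$, then $A\ge C_\eta$ and $Z\ge C$, and then $T$. Now $\mathcal Tv$ satisfies \eqref{Class}, and it has the required symmetry. We also take $A$ and $Z$ large enough for $\V$ to contain the field $\nabla^\perp\big(-\frac12x_1x_2\log(1+|x|^{-2})\big)$, whose gradient is $\lambda J+O(1)$.

Give $\V$ the topology of locally uniform convergence. It is nonempty and convex. It is closed, because the conditions \eqref{Class} pass to weak $L^2_{loc}$ limits of gradients.

Write $U=K*\Omega[v]$. Since $\partial_t\Omega[v]=-\dv(v\,\Omega[v])$, both $\partial_tU$ and $\nabla U$ are bounded in $L^\infty_tL^4_x$, uniformly in $v$. By the inequality $|g|_{L^\infty}\le C|g|_{L^4}^{1/2}|\nabla g|_{L^4}^{1/2}$, the fields $U$ are uniformly H\"older continuous in time, as well as in space. So $\mathcal T(\V)$ is a relatively compact subset of $\V$.

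If $v_n\to v$ in $\V$, the flows converge locally uniformly by Osgood's lemma. Then $\Omega[v_n](t)\to\Omega[v](t)$ pointwise off $\partial H$, and hence in $L^4$ by dominated convergence. Thus $\mathcal Tv_n\to\mathcal Tv$ pointwise, and by equicontinuity locally uniformly. The Schauder--Tychonoff theorem gives a fixed point.
\end{proof}

From now on $v$ is a fixed point and $\Omega=\Omega[v]$. Define
\begin{equation}\label{Solution}
P(t)=\int_0^t(K*\Omega)(s,0)\,ds,\qquad\omega^*(t,x)=\Omega(t,x-P(t)).
\end{equation}
Since $v=K*\Omega-\dot P$, the function $\omega^*$ is a weak solution of \eqref{Euler} on $[0,T]$. By \eqref{Class}, its velocity $u^*$ satisfies
\begin{equation}\label{GradU}
|\nabla u^*(t,x)|\le A+2\lambda(x-P(t)),\qquad\text{and}\qquad|\lambda|_{L^q}\le q\quad(q\ge2).
\end{equation}

\section{$BMO$ Estimates for the Solution}\label{S5}

We now show that the initial vorticity is in $BMO$, and that a large jump across $\partial H$ forms at once. Both facts come from \eqref{DistPhi}.

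\begin{proposition}\label{Initial}
The initial vorticity $\omega_0^*=\Omega(0)$ satisfies $|\omega_0^*|_{BMO}\le C$ and $|\omega_0^*(x)|\le C+\Theta(\lambda(x))$.
\end{proposition}

\begin{proof}
Let $t=0$, $x\in H\setminus\Gamma_0$, and $y=(x_2,0)$. Then $\psi=x_2=\delta_0(y)$ and $\phi(0,y)=h(\psi)$. Since $|x-y|\le\delta_0(x)+3x_2$, we have $D_{\delta_0}(x,y)\le C+|\log(x_2/\delta_0(x))|$. By \eqref{DistPhi},
$$
\sigma(0,x)\le C+\log\frac{x_2}{\delta_0(x)}+\frac12\Big|\log\frac{x_2}{\delta_0(x)}\Big|.
$$
In particular, $\sigma>0$ forces $\delta_0(x)\le Cx_2$, and hence $|x|\le Cx_2$. So $f(0,x)\le C+\Theta(\lambda(x))$, which gives the pointwise bound.

We also obtain $|\omega_0^*|\le C+C\log_+(x_2/\delta_0)$ on $H$. By \eqref{LogInt} and symmetry, the mean of $|\omega_0^*|$ over any ball that meets $\partial H$ is bounded. Every other ball lies in one half-plane, where \eqref{ProfileBounds} applies.
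\end{proof}

Fix $\varphi\in C_c^\infty(B_1)$, odd in $x_2$, with $0\le\varphi\le1/\pi$ on $H$. The number $\mu=\int|\varphi|$ can be taken arbitrarily close to $1$. Put $\varphi_{z,r}(x)=r^{-2}\varphi((x-z)/r)$. For any vorticities $\omega$ and $\bar\omega$, integration by parts gives
\begin{equation}\label{Test}
\osc(\omega,r)\ \ge\ \Big|\int\omega\,\varphi_{z,r}\Big|\ \ge\ \Big|\int\bar\omega\,\varphi_{z,r}\Big|-r^{-2}|\nabla\varphi|_{L^2}|u-\bar u|_{L^2}.
\end{equation}

\begin{proposition}\label{Lower}
For $0\le t\le T$ and $0<r<1$, with $m$ as in \eqref{mDef} and $C$ independent of $\varphi$,
$$
\int\omega^*(t)\,\varphi_{P(t),r}\ \ge\ \mu\,m(t,r)-C.
$$
\end{proposition}

\begin{proof}
Let $x\in H\cap B_r$ with $x\notin\Gamma_t$, and let $y=(y_1,0)$ be the position at time $t$ of the particle that starts at $(\psi(t,x),0)$. Then $\phi(t,y)=h(\psi)$ and $\delta_t(y)=y_1$. By Lemma \ref{Cone}(a), $y_1\ge\psi/2$. We claim that
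$$
\sigma_+(t,x)\ge\frac12\log\frac{y_1}{|x|}-C.
$$
This is trivial if $y_1<|x|$. Otherwise $\delta_t(x)\le2|x|\le2y_1$ and $|x-y|\le2y_1$. Hence $D_{\delta_t}(x,y)\le C+\log(y_1/\delta_t(x))$, and \eqref{DistPhi} gives $\sigma\ge\frac12\log(y_1/\delta_t(x))-C$. This proves the claim.

Combining the claim with Lemma \ref{Cone}(c), we obtain
$$
\sigma_+\ge\frac14t\lambda(x)-\frac12\log\frac{|x|}{x_2}-C,\qquad\lambda(\psi)\ge\frac12\lambda(x)-C.
$$
Since $\kappa/4\ge c$, $\lambda(x)\ge\lambda(r)$, and $|b|\le\pi/2$, it follows that
$$
\Omega(t,x)\ge m(t,r)-\log\frac{|x|}{x_2}-C\qquad\text{on }H\cap B_r.
$$
The mean of $\log(|x|/x_2)$ over $H\cap B_r$ is an absolute constant. Integrating against $\varphi_{0,r}$ and using that both functions are odd in $x_2$, we obtain the result.
\end{proof}

\section{Proofs of the Main Results}\label{S6}

The parameters $\eta,A,Z,T$ are now fixed, and constants may depend on them. We write $\chi_\ell$ for a standard mollifier at scale $\ell$. Mollification does not increase the $BMO$ and $L^\infty$ norms, and $|u_0^*-\chi_\ell*u_0^*|_{L^2}\le C\ell$.

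\begin{proof}[Proof of Theorem \ref{T1}]
Take the solution \eqref{Solution}. The properties of the data are in Propositions \ref{Profile} and \ref{Initial}. By \eqref{GradU}, Lemma \ref{Stab} applies with $\bar\omega=\omega^*$, $F=0$, $L_1=A$, and $L_2=2$. Since $16T<1$, letting $\varepsilon\to0$ proves uniqueness.

The upper bound is \eqref{Upper}. The lower bound $m(t,r)-C$ follows from \eqref{Test} and Proposition \ref{Lower} on letting $\mu\to1$. For $\Theta(s)=cs$ we have $m(t,r)=c\,t\lambda(r)$, which gives \eqref{Main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $C$ bound the constants in Propositions \ref{Initial} and \ref{Lower}. Choose $a>0$ with $Ca\le\epsilon/4$ and $a/\epsilon\le T$. Put $M'=M/a-C>0$, and take the solution $\omega^*$ for $\Theta(s)=\min\{cs,M'\}$. Choose $\varphi$ with $(1-\mu)M\le\epsilon/4$, and then $r$ so small that $m(a\epsilon,r)=M'$.

Let $\omega$ be the smooth solution with data $\omega_0=a\chi_\ell*\omega_0^*$. Then $|\omega_0|_{BMO}\le\epsilon$ and $|\omega_0|_{L^\infty}\le M$. Apply Lemma \ref{Stab} with $\bar\omega(t)=a\omega^*(at)$. It shows that $|u-\bar u|_{L^2}\to0$ uniformly on $[0,1/\epsilon]$ as $\ell\to0$. For small $\ell$ and $\epsilon\le t\le1/\epsilon$, Proposition \ref{Lower} and \eqref{Test} give
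\[
|\omega(t)|_{BMO}\ge\Big|\int\omega(t)\,\varphi_{P(at),r}\Big|\ge a(\mu M'-C)-\frac\epsilon4\ge M-\epsilon.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\epsilon\le1$, take $\omega^*$ for $\Theta(s)=cs$, and fix $\varphi$ with $\mu\ge\frac12$. Since $\omega^*(t)$ has mean zero and uniformly bounded support, $|u^*(t,x)|\le C(1+|x|)^{-2}$. We place small copies of $\omega^*$ near a center of four-fold symmetry, where the larger scales produce almost no strain; compare \cite{EJ2}.

\textbf{The data.} Let $(\epsilon_n)$ take each of the values $\pm\epsilon/k$, $k=1,2,\dots$, infinitely often, and no other values. Let $I_n$ be the closed interval between $0$ and $T/\epsilon_n$. We will choose small scales $\ell_n$ inductively, with $\ell_{n+1}\le\ell_n^4$. Put $a_n=\epsilon_n\lambda(\ell_n)^{-\alpha}$ and $z_n=(\ell_n^{1/2},0)$, let $Q$ be the rotation by $\pi/2$, and define
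$$
\omega_0=\sum_{n\ge1}\omega_{0,n},\qquad\omega_{0,n}(x)=a_n\sum_{i=0}^3(\chi_{\ell_n}*\omega_0^*)\Big(\frac{Q^ix-z_n}{\ell_n}\Big).
$$
This function is compactly supported, smooth away from the origin, and in $L^1\cap L^4$ with bounded norm.

The function $\chi_\ell*\omega_0^*$ is bounded in $BMO$ and $L^1$, and its gradient is at most $C/\ell$. Hence $\osc(\omega_{0,n},r)\le C|a_n|\min\{1,(\ell_n/r)^2,r/\ell_n^2\}$, and so
$$
\Lambda(r)^\alpha\osc(\omega_0,r)\le C\epsilon\sum_n\min\big\{1,(\ell_n/r)^2,(r/\ell_n^2)^{1/2}\big\}\le C\epsilon.
$$
Replacing $\epsilon$ by $\epsilon/C$ gives the required bound on the data.

\textbf{An approximate solution.} Let $\omega^{<n}$ be the smooth global solution with data $\sum_{j<n}\omega_{0,j}$. It is invariant under $Q$, so its flow fixes the origin. For $t\in I_n$, it therefore vanishes on a fixed ball around the origin. There its stream function is harmonic and invariant under $Q$, so $|u^{<n}(t,x)|\le C_n|x|^3$. Here and below, $C_n$ depends on $(\epsilon_j)$ and $\ell_1,\dots,\ell_{n-1}$, but not on $\ell=\ell_n$.

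For $t\in I_n$ we have $a_nt\in[0,T]$, and we set
$$
\bar\omega=\omega^{<n}+\sum_{i=0}^3\omega^i,\qquad\omega^i(t,x)=a_n\,\omega^*\Big(a_nt,\frac{Q^ix-z_n}{\ell}\Big).
$$
Each of the five terms is an exact solution. So $\bar\omega$ satisfies the equation in Lemma \ref{Stab}, with $F$ the sum of the cross terms. We have $|\omega^i|_{L^2}\le C\ell$, and $|u^i|\le C\ell^3/\rho^2$ at distance $\rho$ from $Q^{-i}z_n$. For small $\ell$ and $i\ne j$, this gives
$$
|u^{<n}\omega^i|_{L^2}\le C_n\ell^{5/2},\qquad|u^i\omega^{<n}|_{L^2}\le C_n\ell^3,\qquad|u^i\omega^j|_{L^2}\le C\ell^3.
$$
The mollification and the later blocks give $|u_0-\bar u(0)|_{L^2}\le C\ell^3+C\sum_{j>n}\ell_j^2\le C\ell^3$.

Let $\omega$ be any global weak solution with data $\omega_0$. We apply Lemma \ref{Stab} on $I_n$ with $\varepsilon=C_n\ell^{5/2}$. Conservation of the $L^1$ and $L^4$ norms lets us take $W=C$. By \eqref{GradU} we may take $L_1=C_n$ and $L_2=8|a_n|$, and then $8L_2|t|\le64T<1/100$. Choosing $\ell_n$ small enough in terms of $C_n$, we obtain
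\begin{equation}\label{Close}
|u(t)-\bar u(t)|_{L^2}\le\ell_n^{12/5}\qquad\text{for }t\in I_n.
\end{equation}

\textbf{Conclusion.} Fix $t\ne0$, and choose $k$ with $|t|\le kT/\epsilon$. For the infinitely many $n$ with $\epsilon_n=\sgn(t)\,\epsilon/k$, we have $t\in I_n$. Along this sequence, \eqref{Close} shows that any two weak solutions agree at time $t$.

For these $n$, use \eqref{Test} with center $z_n+\ell_nP(a_nt)$ and radius $r_n=\ell_n^{11/10}$. On this ball $\bar\omega=\omega^0$. Proposition \ref{Lower} with $r=\ell_n^{1/10}$, together with \eqref{Close}, gives
\begin{align*}
\osc(\omega(t),r_n)&\ge|a_n|\Big(\frac c{20}|a_nt|\lambda(\ell_n)-C\Big)-C\ell_n^{1/5}\\
&\ge\frac{c\,\epsilon^2|t|}{20k^2}\lambda(\ell_n)^{1-2\alpha}-C\lambda(\ell_n)^{-\alpha}-C\ell_n^{1/5}.
\end{align*}
The first term dominates because $\alpha<1$, and $\lambda(r_n)=\frac{11}{10}\lambda(\ell_n)$. This completes the proof.
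\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
The space $\mathcal X$ embeds in $L^1\cap L^4$. Consider the set of data whose global weak solutions all satisfy $|\omega(t)|_{BMO}>n$ for $1/n\le|t|\le n$, and have velocities within $1/n$ of one another in $L^2$ for $|t|\le n$. Let $\mathcal U_n$ be its interior in $\mathcal X$. Data in $\bigcap_n\mathcal U_n$ have the stated properties, so by Baire's theorem it suffices to show that each $\mathcal U_n$ is dense.

Let $g_0\in C_c^\infty$ have mean zero. Let $g$ be the datum of Theorem \ref{T3} with $M=n+2$ and $\epsilon<1/n$. It is odd in $x_2$, and after a dilation in space we may assume that $|g|_{\mathcal X}\le2\epsilon$. By time reversal, $-g$ gives the same norm inflation for negative times. Let $\bar\omega$ be the sum of the three smooth solutions with data $g_0$, $g(\cdot-Re_1)$, and $-g(\cdot+Re_1)$.

For $|t|\le n$, the gradient $\nabla\bar u$ is bounded uniformly in $R$, and the cross terms $F$ tend to zero in $L^2$ as $R\to\infty$. Apply Lemma \ref{Stab} with $L_2=0$. If $R$ is large and $\omega_0$ is close to $\bar\omega(0)$ in $\mathcal X$, then $|u-\bar u|_{L^2}$ is as small as we like for every weak solution. The lower bound in Theorem \ref{T3} came from test functions of one fixed radius, so \eqref{Test} shows that $\bar\omega(0)\in\mathcal U_n$. Since $|\bar\omega(0)-g_0|_{\mathcal X}\le4\epsilon$, the set $\mathcal U_n$ is dense.
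\end{proof}

\end{document}
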